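\documentclass{amsart}
\usepackage{amssymb}

\newcommand\pa{\partial}
\newcommand\R{\mathbb R}
\newcommand\eps{\epsilon}
\newcommand\CI{\mathcal C^\infty}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\Fs[1]{\mathcal F(#1)}
\newcommand\hM{\widehat M}
\newcommand\hD{\widehat D}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\dom{\operatorname{dom}}
\newcommand\codim{\operatorname{codim}}
\newcommand\sign{\operatorname{sign}}
\newcommand\erfc{\operatorname{erfc}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Heat asymptotics on manifolds with corners]
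{Heat asymptotics on manifolds with corners and an Atiyah--Patodi--Singer
index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the heat trace of the Hodge Laplacian on a compact manifold
with corners has a complete local expansion, without logarithms, for every
smooth metric. We deduce an index theorem for twisted signature operators,
valid for corners of any codimension, in which the global boundary term is
the $\eta$-invariant of the whole boundary.
\end{abstract}
\maketitle

\section*{Introduction}

In this paper we extend two classical results from manifolds with boundary
to compact manifolds with corners. They are the expansion of the heat trace
for small time and the index theorem of Atiyah, Patodi and Singer \cite{APS}
for twisted signature operators. The codimension of the corners is arbitrary.
So is the metric, provided it is smooth up to the boundary. Thus the faces may
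be curved, and may meet at angles which change from point to point.

Let $M$ be such a manifold, of dimension $n,$ and let $\Fs M$ be the set of
its boundary faces, including $M$ itself. Let $\Delta$ be the Hodge Laplacian
on $p$-forms with absolute boundary conditions; the cases $p=0$ and $p=n$
are the Neumann and Dirichlet problems. We show that
\begin{equation}\label{IntroHeat}
\Tr e^{-t\Delta}\sim\sum_{j\ge0}t^{(j-n)/2}\sum_{F\in\Fs M}\int_Fu_{j,F}
\qquad(t\to0),
\end{equation}
where $u_{j,F}$ is a smooth density on $F,$ given by a universal expression
in finitely many derivatives of the metric. There is a similar expansion on
every compact piecewise smooth manifold, for instance on $\pa M$ or on a
smoothly triangulated curvilinear polyhedron.

The problem of finding such an expansion goes back to Kac \cite{Kac} and to
McKean and Singer \cite{McKeanSinger}. Flat polygons and polyhedra were treated
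in \cite{Fedosov,BergSri}, and spaces of piecewise constant curvature by Cheeger
\cite{Cheeger}. For curved polygons in surfaces the first corner terms were
found in \cite{NRS,Schueth,LooiSher}. There are also expansions for
wedge metrics on stratified spaces \cite{BruningSeeley,AGR,HLV}, which in
general contain logarithms. We know of no earlier proof of \eqref{IntroHeat}
for an arbitrary metric.

Our motivation comes from index theory. Melrose and Nistor \cite{MN} computed
$K$-theory invariants of the b-calculus on a manifold with corners and related
them to the $\eta$-invariant. In that calculus the Fredholm property requires an
invertible indicial operator at each face, and there are obstructions to
achieving this \cite{Bunke,CRL}. The index formulae of M\"uller \cite{Muller}
and of Hassell, Mazzeo and Melrose \cite{HMM} in codimension two, and that of
Bunke \cite{Bunke} for tamed operators, concern metrics of product type. They
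involve a separate $\eta$-invariant for each boundary hypersurface.

We treat $\pa M$ instead as a single closed Lipschitz manifold. If $M$ is
oriented and even dimensional, the twisted signature operator induces on
$\pa M$ a self-adjoint operator $A$ with discrete spectrum. We prove that its
$\eta$-function is regular at the origin and that the
Atiyah--Patodi--Singer index is
$$
\Ind=\sum_{F\in\Fs M}\int_F\omega_F-\frac{\eta(A)+\dim\ker A}2 .
$$
Here the $\omega_F$ are local, and $\omega_M$ is the usual characteristic
form. No invertibility or product structure is assumed. In the untwisted case
this gives a formula for the signature. For the product-type metrics of
\cite{MN} all the local boundary terms vanish, and in every codimension
$$
\sign(M)=\int_ML(M)-\tfrac12\eta(A).
$$
The closest earlier formulae of this shape are those of Gilkey \cite{Gilkey}
for a smooth boundary, of Cheeger \cite{Cheeger} for piecewise flat spaces, and
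of Piazza and Vertman \cite{PV} for Witt spaces with wedge metrics.

When the angles vary, so do the singularities of the heat kernel along the
corners. Our proof never describes these singularities. It uses the fact that
the domain of $d$ does not depend on the metric, so that the trace of the heat
operator over a unit cube is a bounded holomorphic function of the metric in the
uniform norm. Cauchy's estimates then replace the construction of a parametrix.
Several ingredients are borrowed. The analysis on Lipschitz manifolds is
due to Teleman \cite{Teleman}. Holomorphic dependence of Hodge--Dirac operators
on bounded coefficients appears in \cite{AKM}, the compactness argument in
\cite{Picard}, and the exponential estimate in \cite{CT}. Freezing the
coefficients at each face is modelled on the indicial maps of \cite{MN}. The
passage from the heat expansion to the index follows \cite{APS}.

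Throughout, $f$ denotes the product of $e^{-z^2}$ and a polynomial. The
singular values of an operator $T$ are written $\mu_j(T),$ its trace norm is
$\|T\|_1,$ and inner products are linear in the first variable.

\section{Piecewise smooth manifolds}

As in \cite{MN}, the boundary hypersurfaces of a manifold with corners are
assumed to be embedded. Let $W$ be a manifold with corners of dimension $N,$
and let $X\subset W$ be a union of faces of dimension $n,$ which we call
{\em cells}. In coordinates centred at one of its points, $X$ coincides near
the origin with a cone
$$
Y=\bigcup_{S\in\cS}Y_S,\qquad
Y_S=\{x\in[0,\infty)^k\times\R^{N-k};\ x_i=0\text{ if }i\le k,\ i\notin S\},
$$
where $\cS$ is a family of subsets of $\{1,\dots,k\}.$ We call $Y$ a
{\em model cone} of $X.$

\begin{definition}
The space $X$ is a piecewise smooth manifold if each of its model cones is
bi-Lipschitz homeomorphic to $\R^n$ or to a closed half-space. A metric on
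$X$ consists of a smooth Riemannian metric on each closed cell.
\end{definition}

No matching of the metrics is required. A compact manifold with corners $M$
is an example, with one cell. So is $\pa M,$ since projection along
$(1,\dots,1)$ maps the boundary of an orthant onto a hyperplane by a
bi-Lipschitz homeomorphism. For the same reason
$$
\hM=\pa\big(M\times[0,\infty)\big)=M\cup\big(\pa M\times[0,\infty)\big)
$$
is an example. A finite triangulated PL manifold, with or without boundary, is
another, since it is a union of faces of a simplex. Below, $X$ is either
compact, or one of $\hM$ and $\pa M\times\R$ with data which are
translation invariant on the cylinder.

Let $E$ be a smooth Hermitian bundle over $W$ with a unitary connection. We let
$d_E$ act on $E$-valued $L^2$ forms with its maximal domain. This consists of
the forms whose distributional derivative, computed in the interior of Lipschitz
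charts, is in $L^2.$ We use two standard facts \cite{GKS,Teleman}. First,
pull-back by a bi-Lipschitz homeomorphism preserves the maximal domain and
commutes with $d.$ Second, if $X$ is oriented and without boundary, Stokes'
formula holds on the maximal domain. Then $d_E^*=\pm*d_E*,$ with equality of
domains.

The operator we study is
$$
D=d_E+d_E^*,\qquad\dom D=\dom d_E\cap\dom d_E^* .
$$
It is self-adjoint. For the trivial connection this holds because $d$ is closed,
densely defined and of square zero. In general, add a complementary bundle to
$E;$ the connection then contributes a bounded perturbation. When $X=M$ and
$E$ is trivial, $D^2$ is the Hodge Laplacian with absolute boundary
conditions.

Fix coordinates and a unitary frame of $E,$ with connection form $\theta.$
Give each $Y_S$ the Euclidean metric, and let $\delta$ be the corresponding
adjoint of $d$ on $Y.$ The true inner product on forms is
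$\langle Gu,v\rangle,$ where on each cell $G$ is a positive matrix depending
smoothly on the coefficients of the metric. In the coordinate patch
\begin{equation}\label{LocalForm}
D=d+G^{-1}\delta G+Z,\qquad Z=\theta\wedge{}+G^{-1}(\theta\wedge{})^*G .
\end{equation}

Let $b$ be an endomorphism of the bundle of $E$-valued forms, smooth on each
cell. We give weight $|\alpha|$ to the derivatives $\pa^\alpha$ of the metrics
and of $b,$ and weight $|\alpha|+1$ to $\pa^\alpha\theta.$ A {\em local
expression of weight} $l$ is a polynomial in these quantities, homogeneous of
weight $l,$ whose coefficients are universal smooth functions of the
undifferentiated metrics. It is required to be linear in $b$ when $b$ is
present, and it is zero if $l<0.$

\section{Operators with bounded coefficients}

We begin with an abstract localization lemma. Let $D$ be a closed operator on
the $L^2$ sections of a Hermitian bundle, and let $r\ge0$ be a function on
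the base. Let $\Pi$ be multiplication by the characteristic function of
$\{r=0\}.$ Consider the following conditions, with constants $C_0,C_1\ge1.$

\smallskip
(A) If $\psi$ is smooth and bounded with bounded derivative, then $\psi(r)$
preserves $\dom D$ and $[D,\psi(r)]=\psi'(r)\sigma.$ Here $\sigma$ is a
fixed bundle map of norm at most $C_0.$

(B) $\|(z-D)^{-1}\|\le C_0/|z|$ whenever $|\Im z|\ge\frac12|\Re z|+C_0.$

(C) $\mu_j\big(1_{r\le4n}(z_0-D)^{-1}\big)\le C_1j^{-1/n},$ where $z_0=iC_0.$
\smallskip

Let $\Gamma$ be the curve $|\Im z|=\frac12|\Re z|+2C_0^2,$ oriented positively
around the real axis. Since $f$ has Gaussian decay on $\Gamma,$ we may set
$$
f(D)=\frac1{2\pi i}\int_\Gamma f(z)(z-D)^{-1}\,dz .
$$
For self-adjoint $D$ this agrees with the spectral calculus.

We say that two such operators {\em agree for} $r<R$ if the bundles and the
functions $r$ are identified over $\{r<R\},$ and the operators have the same
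domain and the same action on sections supported in $\{r\le R'\},$ for every
$R'<R.$

\begin{lemma}\label{Abstract}
If $D$ satisfies {\rm(A), (B)} and {\rm(C)}, then $\mu_j(\Pi f(D))\le Cj^{-4}.$
If $D'$ also satisfies them, and agrees with $D$ for $r<R,$ then
$$
\|\Pi\big(f(D)-f(D')\big)\Pi\|_1\le Ce^{-R/2}.
$$
The constant $C$ depends only on $n,$ $f,$ $C_0$ and $C_1,$ and is bounded
by a polynomial in $C_1.$
\end{lemma}

\begin{proof}
We show by induction on $m\le4n,$ for all $f$ at once, that
$$
\mu_j\big(1_{r\le4n-m}f(D)\big)\le Cj^{-m/n}.
$$
This is clear for $m=0.$ Let $\chi$ be a smooth function of $r$ which is
$1$ for $r\le4n-m-1$ and $0$ for $r\ge4n-m.$ With $f_1=(z_0-z)f$ we have
$$
\chi f(D)=1_{r\le4n}(z_0-D)^{-1}\big(\chi f_1(D)-[D,\chi]f(D)\big).
$$
The induction hypothesis applies to both terms in the bracket. The next case
follows from (C) and $\mu_{i+j-1}(T_1T_2)\le\mu_i(T_1)\mu_j(T_2).$ The case
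$m=4n$ is the first assertion.

For the second we may assume $R\ge3.$ Let $z\in\Gamma,$ and let $\rho,\rho'$
be the two resolvents at $z.$ If $|\psi'|\le1,$ then
$$
e^{\psi(r)}(z-D')e^{-\psi(r)}=z-D'+\psi'(r)\sigma'
$$
has inverse of norm at most $2C_0/|z|.$ Choosing $\psi(0)=0$ and
$\psi\ge R-3$ on $[R-2,\infty),$ we get
$\|1_{r\ge R-2}\,\rho'\Pi\|\le Ce^{-R}.$ Now let $\chi$ be $1$ for
$r\le R-2$ and $0$ for $r\ge R-1.$ Then
$\chi\rho'=\rho\chi-\rho[D',\chi]\rho',$ so
$\|\Pi(\rho-\rho')\Pi\|\le Ce^{-R}.$

It follows that $T=\Pi(f(D)-f(D'))\Pi$ has norm at most $Ce^{-R}.$ It also
satisfies $\mu_j(T)\le Cj^{-4}.$ The geometric mean of these bounds is
$\mu_j(T)\le Ce^{-R/2}j^{-2}.$
\end{proof}

\begin{corollary}\label{Scaling}
Let $D$ and $D'$ be bounded perturbations of self-adjoint operators. Suppose
that both satisfy {\rm(A)}, and that for both
$\mu_j(1_{r\le1}(z-D)^{-1})=O(j^{-1/n})$ at some point $z$ of the resolvent
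set. If they agree for $r<R_0,$ where $R_0>0,$ then
$$
\|\Pi\big(f(\eps D)-f(\eps D')\big)\Pi\|_1=O(\eps^\infty)\qquad(\eps\to0).
$$
\end{corollary}

\begin{proof}
Apply Lemma~\ref{Abstract} to $\eps D,$ $\eps D'$ and $r/\eps.$ Conditions
(A) and (B) hold uniformly. Condition (C) holds with $C_1=O(1/\eps),$ because
$(z-D)(z_0-\eps D)^{-1}$ has norm $O(1/\eps).$ Finally $R=R_0/\eps.$
\end{proof}

We now verify the conditions for operators of the form \eqref{LocalForm} on a
model cone $Y.$ A {\em coefficient} is a family $a=(G_S,Z_S)_{S\in\cS}$ of
bounded Borel matrix functions on $\R^N.$ The coefficients form a complex
Banach space under the supremum norm. Fix $0<\kappa<1.$ Let $\cU_0$ be the set
of coefficients such that, at every point,
$$
G_S=G_S^*,\qquad\kappa\le G_S\le\kappa^{-1},\qquad\|Z_S\|\le\kappa^{-1}.
$$
Let $\cU$ be the open $\kappa/4$-neighborhood of $\cU_0.$ For $a\in\cU,$
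restrict $G_S$ and $Z_S$ to $Y_S$ and put
$$
D_a=d+G^{-1}\delta G+Z,\qquad
\dom D_a=\{u\in\dom d;\ Gu\in\dom\delta\}.
$$
Condition (A) holds uniformly for every $1$-Lipschitz function $r,$ with
$\sigma=dr\wedge{}-G^{-1}(dr\wedge{})^*G.$

\begin{lemma}\label{Resolvent}
The operators $D_a,$ $a\in\cU,$ satisfy {\rm(B)} with a constant depending
only on $\kappa.$ For $z$ as in {\rm(B)} the resolvent is holomorphic in $a,$
and
\begin{equation}\label{Graph}
\|du\|+\|\delta Gu\|\le C\|(z-D_a)u\|,\qquad u\in\dom D_a.
\end{equation}
\end{lemma}

\begin{proof}
A Neumann series reduces us to the case $Z=0.$ On $\dom d$ use the norm
given by $\|v\|_z^2=|z|^2\|v\|^2+\|dv\|^2,$ and consider the form
$$
q(w,v)=z^2\langle Gw,v\rangle-\langle G\,dw,dv\rangle .
$$
If $|\Im z|\ge\frac12|\Re z|$ and $\lambda_1,\lambda_2\ge0,$ then
$|z^2\lambda_1-\lambda_2|\ge5^{-1/2}(|z|^2\lambda_1+\lambda_2).$ Hence
$|q(v,v)|\ge\kappa(5^{-1/2}-\frac14)\|v\|_z^2$ for all $a\in\cU.$

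Let $\varphi\in L^2.$ By the Lax--Milgram lemma there is a unique $w\in\dom d$
with
\begin{equation}\label{Weak}
q(w,v)=z\langle G\varphi,v\rangle+\langle G\varphi,dv\rangle
\qquad(v\in\dom d).
\end{equation}
It satisfies $\|w\|_z\le C\|\varphi\|.$ The map $\varphi\mapsto w$ is
holomorphic in $G,$ since both sides of \eqref{Weak} are linear in $G.$

Put $u=w+z^{-1}dw,$ so that $du=dw.$ Replacing $v$ by $dv$ in \eqref{Weak}
gives $\langle Gw,dv\rangle=z^{-1}\langle G\varphi,dv\rangle.$ Together with
\eqref{Weak} itself this yields
$$
\langle Gu,dv\rangle=\langle G(zw-\varphi),v\rangle .
$$
Thus $G^{-1}\delta Gu=zw-\varphi,$ and therefore $(z-D_a)u=\varphi.$ The
bounds on $u,$ $du$ and $\delta Gu$ follow from the bound on $w.$

For uniqueness, suppose $(z-D_a)u=0$ and put
$w=u-z^{-1}du=z^{-1}G^{-1}\delta Gu.$ Then
$$
q(w,v)=\langle G(zu-du),dv\rangle=\langle\delta Gu,dv\rangle=0
$$
for all $v.$ So $w=0.$ Then $du=dw=0,$ and $u=0.$
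\end{proof}

\begin{lemma}\label{Compact}
If $B\subset Y$ is bounded, then
$\mu_j(1_B(z_0-D_a)^{-1})\le Cj^{-1/n}$ for $a\in\cU.$ The constant depends
only on $\kappa,$ $Y,$ the rank of $E$ and the diameter of $B.$
\end{lemma}

\begin{proof}
Let $\chi$ be a $1$-Lipschitz cutoff equal to $1$ on $B,$ and put
$u=\chi(z_0-D_a)^{-1}\varphi.$ By \eqref{Graph},
$$
\|u\|+\|du\|+\|\delta Gu\|\le C\|\varphi\|.
$$
Transport $u$ and the form $\langle G\cdot,\cdot\rangle$ to $\R^n,$ or to a
half-space, by a fixed bi-Lipschitz map. The estimate persists with a new matrix
$G,$ which is bounded and has real part bounded below by a positive constant.

In the case of a half-space, extend $u$ and $G$ evenly by the reflection
$\iota$ in the boundary. Then $du$ is the even extension of the original
$du.$ Moreover $\langle Gu,dv\rangle$ equals the pairing of $Gu$ with
$d(v+\iota^*v)$ over the half-space. So the estimate again persists. As $u$
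has support of bounded diameter, we may now regard it as a form on a fixed flat
torus.

Let $P$ be the orthogonal projection onto exact forms on the torus. By Fourier
series, both $(1-P)u$ and $PGu$ have $H^1$ norm at most $C\|\varphi\|.$ The
operator $PGP$ is uniformly invertible on the range of $P,$ and
$$
u=(1-P)u+(PGP)^{-1}\big(PGu-PG(1-P)u\big).
$$
Hence $\varphi\mapsto u$ is a sum of two maps which factor, with uniform bounds,
through the embedding $H^1\to L^2.$ The singular values of this embedding are
$O(j^{-1/n}).$
\end{proof}

\begin{corollary}\label{Weyl}
On a piecewise smooth manifold, $\mu_j(1_B(i-D)^{-1})=O(j^{-1/n})$ for every
compact set $B.$ In particular, if $X$ is compact, $D$ has discrete
spectrum with $O(\lambda^n)$ eigenvalues in $[-\lambda,\lambda].$
\end{corollary}

\begin{proof}
Let $\chi$ be a Lipschitz function supported in a coordinate patch. Choose
$a$ so that $D_a=D$ near its support $B'.$ Then
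$$
\chi(i-D)^{-1}=1_{B'}(z_0-D_a)^{-1}\cdot(z_0-D)\chi(i-D)^{-1},
$$
and the last factor is bounded. Use Lemma~\ref{Compact} and a partition of unity.
\end{proof}

\section{The model traces}

Fix a model cone $Y$ and one of its cells. After renumbering, the cell is
$Y_{S_0}$ with $S_0=\{1,\dots,q\}.$ We identify its linear span with $\R^n,$
so that $Y_{S_0}=\{x\in\R^n;\ x_1,\dots,x_q\ge0\}.$

We shall keep a unit cube fixed and move the walls of the cone. Let
$\xi\in(\R\cup\{\infty\})^q,$ and put $\xi_i=0$ for $q<i\le k.$ Define
$Y^\xi$ to be the union of the cells
$$
Y_S^\xi=\{y\in\R^N;\ y_i\ge-\xi_i\text{ if }i\in S,\quad
y_i=-\xi_i\text{ if }i\le k,\ i\notin S\},
$$
over those $S\in\cS$ which contain every $i$ with $\xi_i=\infty.$ If all
$\xi_i$ are finite, this is a translate of $Y.$ In general it is a translate
of the model cone at a point of $Y_{S_0}.$ Only finitely many cones occur up to
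translation, so the estimates of the last section are uniform in $\xi.$ We write
$\xi^{(i)}$ for the result of replacing $\xi_i$ by $\infty.$

Let $Q=[0,1]^n\subset\R^n,$ and let $r$ be the distance to $Q$ in $\R^N.$
A bounded matrix function $b$ on $Q$ defines an endomorphism over
$Q\cap Y_{S_0}^\xi,$ which we extend by zero. With $D_a$ acting on $Y^\xi,$ put
$$
\Phi_\xi(a,b)=\Tr\big(b\,f(D_a)\Pi\big),\qquad a\in\cU .
$$
This is linear in $b,$ and it vanishes if some $\xi_i\le-1.$

\begin{proposition}\label{Holomorphic}
The function $\Phi_\xi$ is holomorphic in $a\in\cU.$ Uniformly in $a$ and
$\xi,$
\begin{gather}
|\Phi_\xi(a,b)|\le C\|b\|,\label{P1}\\
|\Phi_\xi(a,b)-\Phi_\xi(a',b)|\le Ce^{-R/2}\|b\|
\quad\text{if $a=a'$ on $\{r<R\}$},\label{P2}\\
|\Phi_\xi(a,b)-\Phi_{\xi^{(i)}}(a,b)|\le Ce^{-\xi_i/2}\|b\|.\label{P3}
\end{gather}
\end{proposition}

\begin{proof}
By Lemmas~\ref{Resolvent} and \ref{Compact}, the operators $D_a$ satisfy (A),
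(B) and (C) uniformly. The three estimates then follow from
Lemma~\ref{Abstract}. For \eqref{P3}, observe that $Y^\xi$ and $Y^{\xi^{(i)}}$
coincide where $r<\xi_i.$

The operator $bf(D_a)\Pi$ is holomorphic in the operator norm and bounded in
the trace norm. Its partial traces in an orthonormal basis are therefore uniformly
bounded holomorphic functions. They converge pointwise to $\Phi_\xi,$ which is
thus holomorphic.
\end{proof}

Now let $a=(G,Z)\in\cU_0$ be smooth with all derivatives bounded, and let $b$
be smooth and compactly supported on $\R^n.$ For $x\in\R^n$ and
$|\eps|\le1$ define
$$
a_{x,\eps}(y)=\big(G(x+\eps y),\,\eps Z(x+\eps y)\big),\qquad
b_{x,\eps}(y)=b(x+\eps y),
$$
and
$$
K(x,\eps,\xi)=\Phi_\xi(a_{x,\eps},b_{x,\eps}).
$$
The map $\eps\mapsto a_{x,\eps}$ is not continuous at $0$ in the supremum
norm. The decay in \eqref{P2} compensates for this.

\begin{proposition}\label{Smooth}
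The function $K$ is smooth in $(x,\eps).$ For every derivative $\pa^\alpha$
in these variables,
\begin{equation}\label{KBounds}
|\pa^\alpha K|\le C_\alpha,\qquad
|\pa^\alpha K(x,\eps,\xi)-\pa^\alpha K(x,\eps,\xi^{(i)})|
\le C_\alpha e^{-\xi_i/4}.
\end{equation}
At $\eps=0,$ $\pa^\alpha K$ is a polynomial of weight $|\alpha|$ in the
derivatives of $G,$ $Z$ and $b$ at $x,$ with $\pa^\beta Z$ of weight
$|\beta|+1.$ Its coefficients are universal functions of $G(x)$ and $\xi.$
They are smooth in $G(x),$ and their derivatives in $G(x)$ satisfy
\eqref{KBounds}.
\end{proposition}

\begin{proof}
For an integer $R\ge1,$ let $a^R$ equal $a$ on $\{r<R\}$ and $(1,0)$
elsewhere. This affine operation preserves $\cU_0$ and $\cU.$ The map
$(x,\eps)\mapsto(a_{x,\eps})^R$ is smooth with values in the Banach space of
coefficients. Its derivatives of order $l$ are $O(R^l).$

If $\Psi$ is a bounded holomorphic function on $\cU,$ Cauchy's estimates bound
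each of its Fr\'echet derivatives on $\cU_0$ by a constant times
$\sup|\Psi|.$ The chain rule then gives
\begin{equation}\label{Cauchy}
\big|\pa^\alpha\Psi\big((a_{x,\eps})^R\big)\big|
\le C_\alpha R^{|\alpha|}\sup_{\cU}|\Psi| .
\end{equation}
The same holds when $\Psi$ also depends linearly on $b_{x,\eps},$ since the
latter is smooth in $(x,\eps)$ as a bounded function on $Q.$

Let $K^R=\Phi_\xi((a_{x,\eps})^R,b_{x,\eps}).$ By \eqref{P2}, $K^R\to K.$ Apply
\eqref{Cauchy}, with $R+1$ in place of $R,$ to
$\Psi(a)=\Phi_\xi(a^{R+1},b)-\Phi_\xi(a^R,b).$ By \eqref{P2} again,
$$
|\pa^\alpha(K^{R+1}-K^R)|\le C_\alpha R^{|\alpha|}e^{-R/2}.
$$
Thus $K^R\to K$ with all derivatives, and
$|\pa^\alpha(K-K^R)|\le C_\alpha e^{-R/4}.$ With \eqref{P1} and \eqref{Cauchy}
for $R=1,$ this proves smoothness and the first bound.

Next apply \eqref{Cauchy} to $\Psi=\Phi_\xi-\Phi_{\xi^{(i)}},$ and use
\eqref{P3}. This bounds the difference of the two values of $\pa^\alpha K^R$ by
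$C_\alpha R^{|\alpha|}e^{-\xi_i/2}.$ For $\xi_i>0,$ taking
$R=\lceil\xi_i\rceil$ gives the second bound. For $\xi_i\le0$ it follows from
the first.

Finally, $a_{x,0}=(G(x),0)$ and, for $l\ge1,$
$$
\pa_\eps^la_{x,\eps}\big|_{\eps=0}
=\big((y\cdot\pa)^lG(x),\ l\,(y\cdot\pa)^{l-1}Z(x)\big).
$$
So $\pa^\alpha K^R|_{\eps=0}$ is a polynomial of the stated kind. Its
coefficients are Fr\'echet derivatives of $\Phi_\xi$ at $(G(x),0)^R,$ evaluated
on monomials in $y$ cut off to $\{r<R\}.$ Their derivatives in $G(x)$ have the
same form. The preceding estimates apply to each of these quantities, so we may
let $R\to\infty.$
\end{proof}

We also note that $K$ is continuous in the finite components of $\xi.$
Indeed, moving the walls amounts to translating $Q,$ $a$ and $b.$ The
translates of $a_{x,\eps}$ vary continuously in norm, and those of the
characteristic function of $Q$ vary strongly continuously, which suffices
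against an operator of trace class.

\section{Computation of the heat asymptotics}

We can now prove the general expansion.

\begin{theorem}\label{Expansion}
Let $X$ be a piecewise smooth manifold of dimension $n,$ with any metric. Let
$b$ be a compactly supported endomorphism of the $E$-valued forms, smooth on
each cell. Then
$$
\Tr\big(b\,f(\eps D)\big)\sim\sum_{j\ge0}c_j(b)\,\eps^{j-n}\qquad(\eps\to0).
$$
If $b$ is supported in a coordinate patch, then
$c_j(b)=\sum_F\int_FP_{j,F}\,dx.$ The sum is over the faces $F$ of the cells,
and $P_{j,F}$ is a local expression of weight $j-(n-\dim F),$ which involves
only the cells containing $F.$
\end{theorem}

\begin{proof}
By linearity we may assume that $b$ is supported in a coordinate patch and
vanishes on every cell except $Y_{S_0}.$ Extend $b$ to a smooth compactly
supported function on $\R^n.$ Extend the matrices $G_S$ and $Z_S$ of
\eqref{LocalForm} from a neighborhood of its support to $\R^N.$ We do this so
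that they are independent of the $x_i$ with $i\le k,$ $i\notin S,$ and
constant outside a compact set in the remaining variables. We may keep $G_S$
positive, so the result is a coefficient $a\in\cU_0$ for some $\kappa.$

The operator $D_a$ on $Y$ is a bounded perturbation of one which is
self-adjoint for the inner product defined by $G.$ By Lemma~\ref{Compact} and
Corollaries~\ref{Scaling} and \ref{Weyl}, replacing $D$ by $D_a$ changes the
trace by $O(\eps^\infty).$

The characteristic functions of the cubes $x+\eps Q,$ $x\in\R^n,$ integrate in
$x$ to the constant $\eps^n.$ Insert this identity in the trace. For each $x,$
use the rescaled coordinate $y$ of the point $x+\eps y,$ leaving the components
of forms unchanged. This turns $Y$ into $Y^\xi$ with $\xi=x'/\eps,$ where
$x'=(x_1,\dots,x_q).$ It turns $\eps D_a$ into the operator with coefficient
$a_{x,\eps}.$ Therefore
\begin{equation}\label{TraceIntegral}
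\Tr\big(b\,f(\eps D_a)\big)=\eps^{-n}\int_{\R^n}K(x,\eps,x'/\eps)\,dx .
\end{equation}

We separate the contributions of the faces by inclusion and exclusion. Define
commuting operators on functions of $\xi$ by
$(T_iK)(\xi)=1_{\xi_i>0}\,K(\xi^{(i)}).$ Then
$$
K=\sum_{I\subset S_0}\ \prod_{i\in I}(1-T_i)\prod_{j\in S_0\setminus I}T_j\,K
=\sum_{I\subset S_0}K_I(x,\eps,\xi_I)\prod_{j\in S_0\setminus I}1_{\xi_j>0},
$$
where $K_I$ depends on $\xi$ only through $\xi_I=(\xi_i)_{i\in I}.$ The
function $K_I$ vanishes if some $\xi_i\le-1.$ Applying \eqref{KBounds} to the
factor $1-T_i$ for which $\xi_i$ is largest, we find for $I\ne\emptyset$
\begin{equation}\label{Decay}
|\pa^\alpha K_I|\le C_\alpha\exp\big(-\tfrac14\max_{i\in I}|\xi_i|\big).
\end{equation}

Let $F_I$ be the face of $Y_{S_0}$ on which $x_i=0$ for $i\in I.$ Substituting
$x_i=\eps\xi_i$ for $i\in I,$ we see that the contribution of $K_I$ to
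\eqref{TraceIntegral} is
$$
\eps^{|I|-n}\int_{F_I}\int_{\R^I}K_I(x+\eps\xi_I,\eps,\xi_I)\,d\xi_I\,dx .
$$
The integrand is supported in a fixed compact set of $x\in F_I.$ Each derivative
in $\eps$ introduces at most one power of $\xi_I.$ By \eqref{Decay} the double
integral is thus a smooth function of $\eps\in[0,1],$ and its Taylor series
gives the expansion.

By Proposition~\ref{Smooth}, the Taylor coefficient of order $l$ is the integral
over $F_I$ of a local expression of weight $l.$ Only cells containing $F_I$
occur in $K_I.$ By the choice of extensions, only the original derivatives of
their coefficients at points of $F_I$ are involved.
\end{proof}

The integrands $P_{j,F}$ depend on the coordinates, since derivatives can be
moved from one face to another by integration by parts. On a compact Riemannian
manifold with corners $M$ this ambiguity can be removed. Call a linear functional
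$\Lambda$ on $\CI(M)$ {\em local of weight} $j$ if, in each coordinate patch,
$\Lambda(\phi)$ is a sum of integrals over the faces $F$ of local expressions
of weight $j-\codim F,$ with $\phi$ in the role of $b.$ Write $NF$ for the
orthogonal complement of $TF.$

\begin{lemma}\label{NormalForm}
If $\Lambda$ is local of weight $j,$ there are unique smooth sections
$u_{F,l}$ of the symmetric powers $S^lNF,$ almost all zero, such that
$$
\Lambda(\phi)=\sum_{F\in\Fs M}\sum_{l\ge0}
\int_F\langle u_{F,l},\nabla^l\phi\rangle\,d\mathrm{vol}_F .
$$
They are local expressions of weight $j-\codim F-l.$ Their restrictions to an
open set are determined by the values of $\Lambda$ on functions supported there.
\end{lemma}

\begin{proof}
In a coordinate patch, $\pa^\alpha\phi|_F$ is a linear combination of tangential
derivatives of the normal components of the tensors $\nabla^l\phi.$ This follows
by induction on $|\alpha|$ from $TM|_F=TF\oplus NF,$ and the substitution
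preserves weights. Integrate the tangential derivatives by parts. The boundary
terms lie on faces of the next codimension and have weight one less. Treating the
faces in order of increasing codimension gives the required form in the patch.

Suppose such a sum vanishes for all $\phi$ supported in an open set, and let
$F$ have least codimension among the faces with some $u_{F,l}$ nonzero there.
If $\phi$ is supported near an interior point of $F,$ only $F$ contributes.
The normal derivatives of $\phi$ along $F$ can be prescribed freely, which is a
contradiction. This proves local uniqueness, and hence that the sections agree on
overlapping patches.
\end{proof}

In particular $\Lambda(1)$ is the sum of the integrals of the densities
$u_{F,0}\,d\mathrm{vol}_F.$ We call these the {\em densities of} $\Lambda.$

\begin{theorem}\label{HeatCorners}
Let $M$ be a compact manifold with corners, with any smooth metric. Let
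$\Delta$ be the Hodge Laplacian on $p$-forms with absolute boundary conditions.
Then
$$
\Tr e^{-t\Delta}\sim\sum_{j\ge0}t^{(j-n)/2}\sum_{F\in\Fs M}\int_Fu_{j,F}.
$$
Each $u_{j,F}$ is a smooth density on the closed face $F.$ It is a local
expression in the metric of weight $j-\codim F,$ and is invariant under local
isometries.
\end{theorem}

\begin{proof}
Take $f=e^{-z^2}$ and $\eps=\sqrt t$ in Theorem~\ref{Expansion}, and let $b$
be $\phi$ times the projection onto $p$-forms. The functional
$\phi\mapsto c_j(b)$ is local of weight $j.$ Let the $u_{j,F}$ be its
densities. The functional is preserved by local isometries, by
Corollary~\ref{Scaling}, and hence so are its densities.
\end{proof}

\section{An index theorem for manifolds with corners}

Let $M$ now be compact, oriented and of even dimension $n,$ with a metric $g$
and a Hermitian bundle $E$ with unitary connection. Give $\pa M$ the induced
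metric. Give $\hM$ the metric which is $g$ on $M$ and $ds^2+g|_{\pa M}$ on
$\pa M\times[0,\infty).$ We pull $E$ back to $\hM$ and extend $s$ by zero
over $M.$

Let $\hD$ and $D_\pa$ be the operators $d_E+d_E^*$ on $\hM$ and $\pa M.$ The
involution $\tau,$ equal to $i^{p(p-1)+n/2}*$ on $p$-forms, is smooth on each
cell of $\hM.$ It anticommutes with $\hD,$ because $d_E^*=-\tau d_E\tau.$

On the cylinder a form is a function of $s$ with values in the space $\cH$ of
forms $u_0+ds\wedge u_1,$ where $u_0,u_1$ are $L^2$ forms on $\pa M.$ Define
$$
\gamma=ds\wedge{}-(ds\wedge{})^*,\qquad
\cA(u_0+ds\wedge u_1)=\gamma\,(D_\pa u_0-ds\wedge D_\pa u_1).
$$
Then $\gamma$ is unitary with $\gamma^2=-1,$ and it anticommutes with $\cA$
and $\tau.$ The operator $\cA$ is self-adjoint and commutes with $\tau.$ By
Corollary~\ref{Weyl} it has $O(\lambda^{n-1})$ eigenvalues in
$[-\lambda,\lambda].$ On $\pa M\times\R,$
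\begin{equation}\label{Cylinder}
D=\gamma(\pa_s-\cA),\qquad
\dom D=H^1(\R;\cH)\cap L^2(\R;\dom\cA).
\end{equation}
Indeed, both sides are self-adjoint. They agree on products of a test function of
$s$ with an element of $\dom\cA,$ and these span a core for the right side.

Let $\cH^\pm$ be the eigenspaces of $\tau,$ and let $A$ be the restriction of
$\cA$ to $\cH^+.$ Under $u\mapsto u_0$ this is the odd signature operator on
all $E$-valued forms on $\pa M.$ Put
$$
h=\dim\ker A=\dim\ker D_\pa,\qquad
\eta_A(z)=\sum_{\lambda\ne0}\sign(\lambda)\,|\lambda|^{-z},
$$
the sum being over the eigenvalues of $A.$

As in \cite{APS}, an {\em extended solution} is a solution of $\hD u=0,$
locally in the domain, which on the cylinder differs by an $L^2$ form from a
constant $u_\infty\in\ker\cA.$ The Atiyah--Patodi--Singer index is
$$
\Ind=\dim\{L^2\text{ solutions with }\tau u=u\}
-\dim\{\text{extended solutions with }\tau u=-u\}.
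$$

\begin{theorem}\label{IndexTheorem}
Both dimensions are finite. The function $\eta_A$ extends meromorphically to the
plane and is regular at $0.$ With $\eta(A)=\eta_A(0),$
\begin{equation}\label{IndexFormula}
\Ind=\sum_{F\in\Fs M}\int_F\omega_F-\frac{\eta(A)+h}2 .
\end{equation}
Here $\omega_F$ is a smooth density on $F,$ given by a local expression of
weight $\dim F$ in the metric and the connection. It is invariant under local
isometries which preserve the connection and the orientation, and it changes sign
with the orientation. The interior term is
$$
\omega_M=\sum_{2k+4l=n}2^k\operatorname{ch}_k(E)\wedge L_l(M).
$$
\end{theorem}

\begin{proof}
We first express the index by a boundary problem. On $\pa M\times(-\infty,2]$ let
$D_0$ be $\gamma(\pa_s-\cA)$ with the boundary condition
$$
u(2)\in V=\cH_{\cA<0}\oplus(\ker\cA\cap\cH^-).
$$
Since $\gamma V=V^\perp,$ $D_0$ is a direct sum of self-adjoint ordinary
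differential operators. On its domain,
$$
\|D_0u\|^2=\|\pa_su\|^2+\|\cA u\|^2-\langle\cA u(2),u(2)\rangle
\ge\|\pa_su\|^2+\|\cA u\|^2 .
$$
On a bounded interval in $s,$ expand in cosines and in eigenvectors of $\cA.$
The eigenvalue bound for $\cA$ then shows that $D_0$ satisfies the conclusion of
Corollary~\ref{Weyl}.

Let $\chi$ be a smooth function of $s,$ equal to $1$ for $s\le\frac12$ and to
$0$ for $s\ge\frac32.$ On $\{s\le2\}\subset\hM$ define $\cD$ by
$$
\cD u=\hD(\chi u)+D_0\big((1-\chi)u\big),
$$
on the set of $u$ for which both terms are defined. By \eqref{Cylinder}, $\hD$
and $D_0$ agree for $0<s<2,$ so $\cD$ is symmetric. If $v\in\dom\cD^*,$ then
$\chi v\in\dom\hD^*$ and $(1-\chi)v\in\dom D_0^*.$ Hence $\cD$ is
self-adjoint. Its resolvent has singular values $O(j^{-1/n}),$ by
Corollary~\ref{Weyl} and the corresponding bound for $D_0.$

An element of $\ker\cD$ extends to $\hM$ as $e^{(s-2)\cA}u(2).$ This identifies
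the parts of $\ker\cD$ on which $\tau=\pm1$ with the two spaces in the
definition of $\Ind.$ They are therefore finite dimensional. Since $\cD$
anticommutes with $\tau,$ we have $\Ind=\Tr(\tau e^{-t\cD^2})$ for all $t>0.$

Apply Corollary~\ref{Scaling} twice, with $r=\max(s-\frac32,0)$ and with
$r=\max(\frac12-s,0).$ We obtain
$$
\Ind=\Tr\big(\chi\tau e^{-t\hD^2}\big)
+\Tr\big((1-\chi)\tau e^{-tD_0^2}\big)+O(t^\infty).
$$
The second trace is computed in \cite[\S2]{APS}, one eigenvalue of $A$ at a time.
With $v=2-s$ and $\sign0=1,$ the eigenvalue $\lambda$ contributes the density
$$
\tfrac12\sign(\lambda)\,\pa_v\Big(e^{2|\lambda|v}
\erfc\big(v/\sqrt t+|\lambda|\sqrt t\big)\Big)\,dv .
$$
The function being differentiated is at most $e^{-v^2/t-\lambda^2t}.$ Integration
by parts and the eigenvalue bound show that the second trace is
$J(t)-h/2+O(t^\infty),$ where
$$
J(t)=-\tfrac12\sum_{\lambda\ne0}\sign(\lambda)\erfc(|\lambda|\sqrt t).
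$$
Theorem~\ref{Expansion} applies to the first trace. Consequently
$$
J(t)\sim\Ind+\frac h2-\sum_{j\ge0}c_j(\chi\tau)\,t^{(j-n)/2}.
$$
Now $J$ decays exponentially at infinity, and for $\Re z$ large
$$
\int_0^\infty J(t)\,t^{z-1}\,dt=-\frac{\Gamma(z+\frac12)}{2z\sqrt\pi}\,\eta_A(2z).
$$
The expansion of $J$ has no logarithms, so the left side is meromorphic with only
simple poles. Thus $\eta_A$ is meromorphic and regular at $0.$ Comparing residues
there gives
$$
\Ind=c_n(\chi\tau)-\tfrac12\big(\eta(A)+h\big).
$$

It remains to identify $c_n(\chi\tau).$ On $\pa M\times\R$ the unitary $\gamma$
commutes with $D^2=-\pa_s^2+\cA^2$ and with functions, and it anticommutes with
$\tau.$ Hence
\begin{equation}\label{Vanishing}
\Tr\big(\phi\tau e^{-tD^2}\big)=0\quad\text{on }\pa M\times\R
\end{equation}
for every bounded $\phi$ of compact support. By Corollary~\ref{Scaling},
$c_n(\phi\tau)=0$ on $\hM$ whenever $\phi$ is supported in $\{s>0\}.$

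Pull back $\phi\in\CI(M)$ to $\hM,$ and set $\Lambda(\phi)=c_n(\chi\phi\tau).$ We
have just shown that $\Lambda$ is the same for all compactly supported $\chi$
equal to $1$ near $s=0.$ In a product coordinate patch, Theorem~\ref{Expansion}
writes $\Lambda(\phi)$ as a sum of integrals over faces $F$ of $M$ and over the
products $F\times[0,\infty).$ In the latter the coefficients do not depend on $s.$

Sort the integrals over these products by the number of derivatives falling on
$\chi.$ Those with two or more vanish. Those with one are integrals over $F,$ of
weight $n-\codim F.$ Those with none add up to a multiple of $\int\chi\,ds,$
which must vanish because $\Lambda$ is independent of $\chi.$ So $\Lambda$ is
local of weight $n.$

Let the $\omega_F$ be the densities of $\Lambda.$ Then \eqref{IndexFormula} holds.
A local isometry of $M$ which preserves the connection extends to $\hM,$ where it
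preserves $\hD$ and multiplies $\tau$ by its orientation sign. The invariance
properties thus follow from the uniqueness in Lemma~\ref{NormalForm}. In the
interior of $M,$ $\omega_M$ is the constant term of the usual heat supertrace of
the twisted signature operator. This is the stated form, by the local index theorem
\cite{ABP}.
\end{proof}

For trivial $E$ the index is topological. Let $\sign(M)$ be the signature of the
intersection form on the image of $H^{n/2}(M,\pa M)$ in $H^{n/2}(M).$

\begin{theorem}\label{Signature}
Let $M$ be a compact oriented manifold with corners whose dimension is divisible
by four. For every smooth metric on $M,$
$$
\sign(M)=\int_ML(M)+\sum_{F\ne M}\int_F\omega_F-\tfrac12\eta(A).
$$
\end{theorem}

\begin{proof}
Let $m^\pm$ be the dimensions of the spaces of $L^2$ solutions with $\tau=\pm1.$
Let $V_\infty\subset\ker\cA$ be the space of limits of extended solutions, and put
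$h^\pm=\dim(V_\infty\cap\cH^\pm).$ Then $\Ind=m^+-m^--h^-.$ By
\eqref{IndexFormula} it suffices to prove that
$$
m^+-m^-=\sign(M),\qquad h^-=h/2 .
$$

The $L^2$ solutions represent the reduced $L^2$ cohomology of $\hM,$ and
$m^+-m^-$ is the signature of the wedge pairing in the middle degree. By the two
facts recalled in Section~1, this number is invariant under bi-Lipschitz
homeomorphisms which preserve the orientation.

Choose a vector field on $M$ pointing strictly inward at every boundary
hypersurface, and let $\rho$ be a product of defining functions of the
hypersurfaces. For small $\eps>0,$ $M'=\{\rho\ge\eps\}$ has smooth boundary,
transverse to the vector field. The flow identifies $\pa M'$ with $\pa M,$ and
the region between them with a collar, by bi-Lipschitz maps. Hence $\hM$ is
bi-Lipschitz to the smooth manifold obtained by attaching a cylinder to $M'.$ For
that manifold, \cite[Proposition~4.9]{APS} identifies the $L^2$ harmonic forms
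with the image of relative in absolute cohomology. The signature of their pairing is
therefore $\sign(M')=\sign(M).$

For the second equality, reverse the orientation in \eqref{IndexFormula}. This
changes the signs of $m^+-m^-,$ $\omega_F$ and $\eta(A),$ and interchanges $h^+$
and $h^-.$ Adding the two formulae gives $\dim V_\infty=h^++h^-=h.$

Let $u$ be an extended solution. Then $du=-d^*u,$ and both decay exponentially on
the cylinder. Let $\chi_R(s)=\chi(s-R).$ Since $d^2=0,$
$$
\langle\chi_R\,du,du\rangle=-\langle\chi_R\,du,d^*u\rangle
=-\langle d\chi_R\wedge du,u\rangle\longrightarrow0 .
$$
So $du=d^*u=0.$ Suppose $u$ and $v$ are extended solutions with limits
$u_0+ds\wedge u_1$ and $v_0+ds\wedge v_1.$ Then
$$
0=\langle d(\chi_Ru),v\rangle=\langle d\chi_R\wedge u,v\rangle
\longrightarrow-\langle u_0,v_1\rangle .
$$
Thus $V_\infty\subset V_0\oplus(ds\wedge V_1),$ where $V_0$ and $V_1$ are
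orthogonal subspaces of $\ker D_\pa.$ As $\dim V_\infty=h=\dim\ker D_\pa,$ the
inclusion is an equality. It follows that $V_\infty$ is invariant under
$u_0+ds\wedge u_1\mapsto u_0-ds\wedge u_1.$ This involution anticommutes with
$\tau,$ so $h^+=h^-.$
\end{proof}

The operator $A$ is the sum of two isomorphic operators, acting on forms of even
and of odd degree. So $\frac12\eta(A)$ is the invariant which appears in the
signature theorem of \cite{APS}.

A metric is of {\em product type} if, near each interior point of a face of
codimension $k,$ it has the form $dx_1^2+\dots+dx_k^2+g_0(y,dy)$ in suitable
coordinates.

\begin{corollary}\label{Product}
If the metric in Theorem~\ref{Signature} is of product type, then
$$
\sign(M)=\int_ML(M)-\tfrac12\eta(A).
$$
\end{corollary}

\begin{proof}
If $\codim F\ge2,$ the interchange of $x_1$ and $x_2$ is a local isometry which
fixes $F$ pointwise and reverses the orientation. Hence $\omega_F=0.$ Near an
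interior point of a boundary hypersurface, $\hM$ is isometric to an open subset of
$\pa M\times\R.$ By \eqref{Vanishing} and Corollary~\ref{Scaling}, $\Lambda$
vanishes on functions supported there, and again $\omega_F=0.$
\end{proof}

\section{Final comments}

By Theorem~\ref{Expansion}, the $\zeta$-function of each Hodge Laplacian on a
compact piecewise smooth manifold is meromorphic, has only simple poles, and is
regular at $0.$ Determinants and analytic torsion are therefore defined on these
spaces, and in particular on every compact Riemannian manifold with corners.

The first density contributed by a face has weight zero, so it can be computed on
the flat tangent cone. Consider the Dirichlet problem and a face of codimension two
with dihedral angle $\alpha(x).$ The formula for flat polygons
\cite{McKeanSinger,BergSri} gives
$$
u_{2,F}=(4\pi)^{1-n/2}\,\frac{\pi^2-\alpha(x)^2}{24\pi\alpha(x)}\,d\mathrm{vol}_F .
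$$
For the same reason the term $\omega_F$ at a vertex depends only on the angles
there. If the metric and the connection are flat and the faces are totally geodesic,
the vertices give the only local terms in \eqref{IndexFormula}, as in Cheeger's
formula \cite{Cheeger}.

Two questions are not settled here. We have not evaluated the densities $\omega_F$
in closed form for a general metric. Also, the index theorem has been proved only
for twisted signature operators. For the spin Dirac operator the transmission
conditions across the corners of $\pa M$ depend on the angles, so the operator is
not built from a complex with a fixed domain, and Lemma~\ref{Resolvent} would need
a substitute.

\end{document}
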